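\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\C}{{\mathcal C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Span}{\mathrm{Span}}

\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\hfill$\square$\end{trivlist}}

\begin{document}

\title{A linear-size parametrization of LCD codes, classical groups and exact unitary designs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Linear complementary dual (LCD) codes are used to mask data against side-channel and fault attacks. Carlet, Mesnager, Tang and Qi parametrized these codes by orthogonal matrices, but almost every orthogonal matrix needs a circuit of nearly quadratic size. We show that circuits of linear size can take the place of the whole orthogonal group. For every finite field and every $t\le n/40$, we sample in expected polynomial time a product of $O(tn)$ orthogonal matrices, each acting on boundedly many coordinates, which moves any $t$ vectors \emph{exactly} as a uniformly random orthogonal matrix does. The depth is $O(t\log n)$, and the same holds for the unitary and symplectic groups. It follows that there are LCD codes of every dimension which, together with their duals, meet the Gilbert--Varshamov bound, and for which masking and unmasking cost $O(n)$ operations. We also obtain self-dual codes and stabilizer codes on that bound with encoders of linear size. Finally, we construct exact unitary $t$-designs on $n$ qubits with $O(tn)$ gates and no ancillas, for all $t\le c\sqrt n$. For fixed $t\ge2$, their size and depth are optimal up to constant factors.
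\end{abstract}

\section{Introduction}

We write $\F_q$ for the field of order $q$, and $\wt(x)$ for the Hamming weight of a row vector $x$. An $[n,k]$ code $\C\subseteq\F_q^n$ is an \emph{LCD code} when $\F_q^n=\C\oplus\C^\perp$, and is \emph{self-dual} when $\C=\C^\perp$. Suppose that $G$ and $H$ generate an LCD code and its dual. Then
\begin{align}\label{eq:mask}
(x,y)\longmapsto xG+yH
\end{align}
is a bijection of $\F_q^n$, which we call the \emph{masking map}. In direct sum masking \cite{BCCGM14,CG16}, $x$ is a secret and $y$ is a random mask. The minimum distance of $\C$ measures the resistance of the masked word to probes and to faults. The map (\ref{eq:mask}) and its inverse are evaluated to mask the secret, to recover it, and to check the mask.

LCD codes are due to Massey \cite{Mas92}, and Sendrier \cite{Sen04} proved that they reach the Gilbert--Varshamov (GV) bound. The corresponding theorem for self-dual codes goes back to \cite{MST72}. Carlet, Mesnager, Tang and Qi \cite{CMTQ19} showed that, for $q=2$ and for odd $q$, every LCD code has the form $\C_0Q$, where $Q$ is orthogonal and $\C_0$ is one of at most three standard codes. A random $Q$ gives a code on the GV bound. By counting, however, it needs $\Omega(n^2/\log n)$ gates.

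Without a condition on inner products, much faster codes are known. Spielman \cite{Spi96} constructed asymptotically good codes with encoders of linear size. Druk and Ishai \cite{DI14}, building on \cite{IKOS08}, reached the GV bound. For $q>3$ their codes can be rescaled to LCD codes by \cite{CMTQP18}, but this does not give a fast inverse of (\ref{eq:mask}). Brehm and Resch \cite{BR25} obtained binary codes of rate $1/2$ such that the code and its dual are within $\eta$ of the GV bound and have encoders of size $O_\eta(n)$. They asked about larger fields and about list decoding.

The same question arises for the symplectic group in quantum information. Cleve, Leung, Liu and Wang \cite{CLLW16} implemented a random symplectic matrix that sends each nonzero vector to a uniform one, and hence an exact unitary $2$-design, with $O(n\log n\log\log n)$ gates and with ancillas. They proved the lower bounds $\Omega(n)$ for size and $\Omega(\log n)$ for depth. The standard exact $3$-design is the full Clifford group \cite{Web16,Zhu17}, which needs nearly quadratic size. The exact $t$-designs of \cite{NZO21} have exponential size. Good quantum codes with linear-size or shallow encoders are constructed in \cite{WLZH26,AGHS26}, and shallow approximate designs in \cite{SHH25}.

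We remove the extra cost of the inner product altogether. Our main result, Theorem \ref{thm:main}, gives a random circuit with $O(tn)$ local isometries whose action on $t$-tuples of vectors is exactly that of a uniform element of the orthogonal, unitary or symplectic group. Every property of a random code in an orbit that is proved from moments of bounded order therefore holds for codes of linear complexity. In particular we obtain:
\begin{itemize}
\item LCD codes of every dimension, over every finite field, such that $\C$ and $\C^\perp$ meet the GV bound and both (\ref{eq:mask}) and its inverse have size $O(n)$ and depth $O(\log n)$;
\item self-dual codes and stabilizer codes on the GV bound, with encoders of the same size and depth;
\item exact unitary $t$-designs with $O(tn)$ gates, depth $O(t\log n)$ and no ancillas.
\end{itemize}
To our knowledge, the last statement is new already for $t=2$.

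Section \ref{sec:pre} fixes notation and collects two known results. Section \ref{sec:unip} replaces a large abelian group of isometries by small circuits. Section \ref{sec:mix} shows that boundedly many such groups mix tuples of vectors, with exponentially small error. Section \ref{sec:exact} removes the error. The applications to codes and to unitary designs occupy Sections \ref{sec:codes} and \ref{sec:designs}.

\section{Preliminaries}\label{sec:pre}

The field is fixed and $n$ is sufficiently large in terms of $q$. Implied constants depend only on $q$, unless a subscript says otherwise. The space $V=\F_q^n$ carries one of the following forms:
\begin{itemize}
\item the Euclidean form $\langle u,v\rangle=\sum u_iv_i$;
\item for square $q$, the Hermitian form $\langle u,v\rangle=\sum u_i\bar v_i$, where $\bar\alpha=\alpha^{\sqrt q}$;
\item for even $n$, the symplectic form $\langle u,v\rangle=\sum(u_{2i-1}v_{2i}-u_{2i}v_{2i-1})$.
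\end{itemize}
In the first and third cases we put $\bar\alpha=\alpha$. Let $\epsilon=-1$ in the symplectic case and $\epsilon=1$ otherwise, and write $M^*=\bar M^T$. The isometry group $\G_n$ of the form acts on the right.

For the Euclidean form with $q$ even, let $V_1$ be spanned by the all-one vector $\mathbf 1$. In all other cases let $V_1=\{0\}$. Put $V_0=V_1^\perp$. In the former case $\langle v,\mathbf 1\rangle^2=\langle v,v\rangle$. Hence $\G_n$ always acts trivially on $V_1$ and on $V/V_0$.

A \emph{gate} is an element of $\G_n$ that acts on at most $18$ coordinates and leaves the others untouched. In the symplectic case we require it to act on at most two of the pairs $\{2i-1,2i\}$. An \emph{isometric circuit} is a product of gates. Its size is the number of gates. Its depth is the number of layers, where the gates of a layer use disjoint coordinates. Such a circuit uses no auxiliary storage, and its inverse has the same size and depth.

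A \emph{linear circuit} is an acyclic graph with bounded in-degree and out-degree, in which each non-input node computes a linear combination of its predecessors. Reversing the edges of a circuit for $x\mapsto xA$ gives one for $x\mapsto xA^T$. An isometric circuit yields a linear circuit of comparable size and depth.

Let $\rho_s(Q)$ be the real permutation matrix by which $Q$ acts on $V^s$. For a distribution $\mu$ on $\G_n$, put $P_s(\mu)=\E_\mu\,\rho_s(Q)$. Let $\Pi_s$ be the same average for the uniform distribution. It is the orthogonal projector onto the invariant functions. We call $\mu$ \emph{$t$-uniform} if $P_t(\mu)=\Pi_t$. This means that $\mathbf vQ$ is uniform on the orbit of $\mathbf v$ for every $\mathbf v\in V^t$. The norm of a matrix is its operator norm, and the distance between distributions is total variation distance.

We use the description of the orbits of LCD codes in \cite{CMTQ19}. Here $\mathbf e_i$ is the $i$-th unit vector.

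\begin{proposition}\label{prop:orbits}
Let the form be Euclidean, let $0<k<n$, and let $q$ be $2$ or odd. Every $[n,k]$ LCD code equals $\C_0Q$ with $Q\in\G_n$, where $\C_0$ is one of the following codes:

(i) $\Span\{\mathbf e_1,\ldots,\mathbf e_k\}$;

(ii) for odd $q$, $\Span\{\mathbf e_1,\ldots,\mathbf e_{k-1},\alpha\mathbf e_k+\beta\mathbf e_{k+1}\}$, where $\alpha^2+\beta^2$ is a nonsquare;

(iii) for $q=2$, the direct sum of a repetition code of odd length and a full space, or the dual of such a sum.
\end{proposition}

The next lemma is Spielman's construction \cite{Spi96}. We include the argument because we need it over every field.

\begin{lemma}\label{lem:code}
There is a constant $\delta>0$ with the following property. For each power of two $a$, one can construct in polynomial time an $a\times4a$ matrix $E$, with a linear circuit of size $O(a)$ and depth $O(\log a)$, such that $\wt(xE)\ge\delta a$ for all $x\ne0$.
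\end{lemma}

\begin{proof}
By \cite{CRVW02}, there are constants $\Delta\ge2$, $\gamma>0$ and $a_0$ such that, for each power of two $a\ge a_0$, one can construct the following bipartite graph in polynomial time. It has $2a$ left vertices of degree $\Delta$ and $a/2$ right vertices, and every set $X$ of at most $\gamma a$ left vertices has at least $3\Delta|X|/4$ neighbours. Split the right vertices into vertices of degree at most $4\Delta$. This preserves the expansion and leaves at most $a$ right vertices. At least $\Delta|X|/2\ge|X|$ of them are joined to $X$ by exactly one edge. The adjacency matrix, padded to size $2a\times a$, is therefore a matrix $B_a$ with bounded row and column weights such that
\begin{align*}
\wt(xB_a)\ge\wt(x)\qquad\text{whenever }\wt(x)\le\gamma a.
\end{align*}

Put $\delta=\min\{\gamma/2,1/(2a_0)\}$. For $a\le2a_0$ let $xE_a=(x,0,0,0)$. For larger $a$ let
\begin{align*}
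xE_a=(x,\ y,\ yB_a),\qquad y=xB_{a/2}E_{a/2}.
\end{align*}
If $0<\wt(x)<\delta a$, then $xB_{a/2}\neq0$, so $\wt(y)\ge\delta a/2$ by induction. Either $\wt(y)\ge\delta a$ or $\wt(yB_a)\ge\wt(y)$, and in both cases $\wt(xE_a)\ge\delta a$. The step from $a/2$ to $a$ adds $O(a)$ nodes and constant depth.
\end{proof}

\section{Unipotent isometries with small circuits}\label{sec:unip}

We first construct a random matrix of linear complexity which no linear test distinguishes from a uniform one. We then turn it into an isometric circuit.

A random element $S$ of a finite abelian group has \emph{bias} at most $\beta$ if $|\E\chi(S)|\le\beta$ for every nontrivial character $\chi$. The idea of placing a random sparse map between a code and its transpose comes from \cite{IKOS08,DI14}. We also randomize the positions of the entries, so that one distribution passes all tests.

\begin{lemma}\label{lem:bias}
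Let $E$ be as in Lemma \ref{lem:code}. Let $Y$ be a $4a\times4a$ matrix with independent rows, where row $i$ has a uniform element of $\F_q$ in a uniform position $\pi(i)$ and zeros elsewhere. Then $A=EYE^T$ has bias $2^{-\Omega(a)}$ in the additive group of $a\times a$ matrices. Every value of $A$ has a linear circuit of size $O(a)$ and depth $O(\log a)$.
\end{lemma}

\begin{proof}
A nontrivial character has the form $\chi(A)=\psi(\sum_{k,l}A_{kl}M_{kl})$, where $\psi$ is a nontrivial additive character of $\F_q$ and $M\neq0$. With $N=E^TME$ we have $\chi(A)=\psi(\sum_{i,j}Y_{ij}N_{ij})$. The matrix $N$ is nonzero, and its rows and columns belong to the row space of $E$. So it has at least $\delta a$ nonzero rows, each of weight at least $\delta a$. Hence
\begin{align*}
0\le\E\chi(A)=\prod_i\Pr[N_{i,\pi(i)}=0]\le(1-\delta/4)^{\delta a}.
\end{align*}
The map $x\mapsto xY$ is computed by disjoint binary trees with $4a$ leaves in total, which gives the circuit.
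\end{proof}

A subspace $W\subseteq V$ is \emph{hyperbolic} if it has a basis $e_1,f_1,\ldots,e_m,f_m$ with
\begin{align*}
\langle e_i,e_j\rangle=\langle f_i,f_j\rangle=0,\qquad\langle e_i,f_j\rangle=\delta_{ij}.
\end{align*}
Its \emph{planes} are the spaces $\Span\{e_i,f_i\}$. Writing $(x,z)$ for $\sum_i(x_ie_i+z_if_i)$, we have
\begin{align*}
\langle(x,z),(x',z')\rangle=xz'^*+\epsilon zx'^*.
\end{align*}
Let $\mathcal S_m$ be the additive group of $m\times m$ matrices with $S^*=-\epsilon S$. For any $m\times m$ matrix $M$, the matrix $[M]=M-\epsilon M^*$ lies in $\mathcal S_m$. For $S\in\mathcal S_m$ and invertible $B$, the maps
\begin{align*}
L_S:(x,z)\mapsto(x,\ z+xS),\qquad D_B:(x,z)\mapsto(xB,\ z(B^*)^{-1})
\end{align*}
are isometries of $W$. We extend them by the identity on $W^\perp$. Composing from left to right, we have
\begin{align}\label{eq:conj}
L_SL_{S'}=L_{S+S'},\qquad D_BL_{[M]}D_B^{-1}=L_{[BMB^*]}.
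\end{align}
Let $\mathbb L(W)$ be the group of all $L_S$. Let $\mathbb L'(W)$ be the corresponding group for the hyperbolic basis formed by the pairs $(f_i,\epsilon e_i)$. It consists of the maps $(x,z)\mapsto(x+zS,z)$ with $S\in\mathcal S_m$.

We call $W$ \emph{local} if each plane is supported on at most nine coordinates and each coordinate belongs to the support of at most two planes. In the symplectic case we require the planes to be coordinate pairs. For local $W$, an isometry of the sum of two planes is a gate. Gates on disjoint pairs of planes commute, and each shares coordinates with boundedly many others. They can therefore be applied in constant depth.

For $I,J\subseteq\{1,\ldots,m\}$, let $A_{I,J}$ denote the $m\times m$ matrix with $A$ in rows $I$ and columns $J$, and zeros elsewhere. The next proof computes in registers that already hold other data, in the manner of Ben-Or and Cleve \cite{BC92}.

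\begin{lemma}\label{lem:inplace}
Let $W$ be local with $m$ planes. Suppose that the $a\times a$ matrix $A$ has a linear circuit of depth $d$ with $g$ non-input nodes, among which are $a$ distinct output nodes. If $m\ge2a+g$ and $|I|=|J|=a$, then $L_{[A_{I,J}]}$ has an isometric circuit of size $O(g)$ and depth $O(d)$.
\end{lemma}

\begin{proof}
Identify the inputs with $I$, and the other nodes with a set $K$ disjoint from $I\cup J$. Process the nodes level by level. For each edge $i\to k$ with coefficient $\alpha$, perform $x_k\leftarrow x_k+\alpha x_i$. Let $B_1$ be the resulting invertible matrix. Let $B_0$ be obtained in the same way after omitting the edges that leave $I$.

Write $x_IA'$ for the list of the values of the non-input nodes on input $x_I$. By linearity, $B_1$ acts as $B_0$ does and then adds $x_IA'$ to $x_K$. Thus
\begin{align*}
B=B_0^{-1}B_1=\Id+A'_{I,K}.
\end{align*}
Each elementary operation gives a gate on two planes, and the degrees are bounded. So $D_B$ has size $O(g)$ and depth $O(d)$.

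Let $M$ have a $1$ in position $(o_j,j)$ for each $j\in J$, where $o_j\in K$ is the corresponding output node, and zeros elsewhere. Then $BM=M+A_{I,J}$. Also $MB^*=M$, because $J\cap K=\emptyset$. By (\ref{eq:conj}),
\begin{align*}
L_{[A_{I,J}]}=D_B\,L_{[M]}\,D_B^{-1}\,L_{[M]}^{-1}.
\end{align*}
Finally, $L_{[M]}$ consists of $a$ gates on disjoint pairs of planes.
\end{proof}

\begin{proposition}\label{prop:unip}
Let $W$ be local with $m=\Omega(n)$ planes. There is a distribution on $\mathbb L(W)$ with bias $2^{-\Omega(n)}$, supported on isometric circuits of size $O(n)$ and depth $O(\log n)$, which can be sampled in polynomial time. As a group element, a sample is a product of $O(n)$ independent factors with $O(n)$ possible values each. The same holds for $\mathbb L'(W)$.
\end{proposition}

\begin{proof}
Choose a power of two $a=\Omega(m)$ small enough for Lemma \ref{lem:inplace} to apply to all the circuits of Lemma \ref{lem:bias}. Cover $\{1,\ldots,m\}$ by boundedly many sets $I_1,I_2,\ldots$ of size $a$. Put
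\begin{align*}
S=S_0+\sum_{i,j}\big[A^{(i,j)}_{I_i,I_j}\big],
\end{align*}
where $S_0$ is a uniform diagonal matrix in $\mathcal S_m$, the $A^{(i,j)}$ come from Lemma \ref{lem:bias}, and all choices are independent. Lemma \ref{lem:inplace} and (\ref{eq:conj}) give the circuit for $L_S$.

Each element of $\mathcal S_m$ is the sum of its diagonal and $[M]$, where $M$ is its strictly upper triangular part. So a nontrivial character of $\mathcal S_m$ is nontrivial either on the diagonal matrices or on the image of some homomorphism $A\mapsto[A_{I_i,I_j}]$. Independence and Lemma \ref{lem:bias} give the bias. The independent factors correspond to the entries of $S_0$ and the rows of the matrices $Y$.
\end{proof}

\section{The action of one round on tuples of vectors}\label{sec:mix}

We now show that a product of $72$ groups of the above kind moves tuples almost uniformly. We begin with a single hyperbolic space $W$ with $m$ planes.

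A tuple in $W^s$ is a pair $(X,Z)$ of $s\times m$ matrices. Its Gram matrix is
\begin{align*}
g(X,Z)=XZ^*+\epsilon ZX^*.
\end{align*}
It belongs to the additive group $\mathcal H_s=\{M+\epsilon M^*:M\in\F_q^{s\times s}\}$.

\begin{lemma}\label{lem:resample}
If $X$ has rank $s$, then $Z\mapsto g(X,Z)$ is an additive surjection onto $\mathcal H_s$ with kernel $\{XS:S\in\mathcal S_m\}$. Thus a uniform element of $\mathbb L(W)$ replaces $Z$ by a uniform matrix with the same value of $g(X,Z)$. The symmetric statement holds for $\mathbb L'(W)$ when $Z$ has rank $s$.
\end{lemma}

\begin{proof}
Applying some $D_B$, we may assume $X=(\Id_s\mid0)$. For $Z=(Z_1\mid Z_2)$ we then have $g(X,Z)=Z_1^*+\epsilon Z_1$. This takes every value in $\mathcal H_s$. It vanishes exactly when $Z$ consists of the first $s$ rows of a matrix in $\mathcal S_m$.
\end{proof}

A \emph{sweep} of $W$ is the product of four independent uniform elements of $\mathbb L'(W)$, $\mathbb L(W)$, $\mathbb L'(W)$ and $\mathbb L(W)$, in this order. This is the pattern of a Feistel network; upper and lower triangular groups are also used in \cite{CLLW16}.

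\begin{lemma}\label{lem:sweep}
Apply a sweep to $s$ linearly independent vectors of $W$ with Gram matrix $\Gamma$. The result is within distance $3q^{3s-m}$ of the uniform distribution $\nu_\Gamma$ on
\begin{align*}
\{(X,Z):\ \mathrm{rank}\,X=s,\ g(X,Z)=\Gamma\}.
\end{align*}
\end{lemma}

\begin{proof}
We may assume $m>3s$. Consider a nonzero linear combination $(x,z)$ of the vectors. If $z=0$, the first step leaves $x\neq0$ unchanged. Otherwise Lemma \ref{lem:resample} makes $x$ uniform on a set of size at least $q^{m-1}$. Hence, after the first step, the $X$-part is a matrix $X_0$ of rank $s$, except with probability at most $q^{s+1-m}$. Fix such an $X_0$.

The second step produces a uniform $Z_1$ subject to $g(X_0,Z_1)=\Gamma$. Call $X$ \emph{generic} if the $2s$ rows of $X_0$ and $X$ are independent. All but a fraction $q^{2s-m}$ of the matrices are generic. For generic $X$ the map $Z\mapsto(X_0Z^*,XZ^*)$ is surjective, so
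\begin{align*}
\Pr[g(X,Z_1)=\Gamma]=1/|\mathcal H_s|.
\end{align*}
Condition on this event. The distribution of $Z_1$ is then invariant under adding any matrix whose rows lie in $\{z:X_0z^*=Xz^*=0\}$, a space of dimension $m-2s$. A given nontrivial combination of the rows of $Z_1$ thus vanishes with probability at most $q^{2s-m}$. So $Z_1$ has rank $s$ with conditional probability at least $1-q^{3s-m}$.

For such $Z_1$, the third step produces $X$ with probability $|\mathcal H_s|q^{-sm}$. The fourth step then produces each solution $Z$ of $g(X,Z)=\Gamma$ with the same probability. Therefore each pair $(X,Z)$ with $X$ generic and $g(X,Z)=\Gamma$ has probability at least
\begin{align*}
(1-q^{3s-m})\,|\mathcal H_s|\,q^{-2sm}.
\end{align*}
It has at least this probability under $\nu_\Gamma$ as well. Summing over these pairs, the two distributions have common mass at least $(1-q^{3s-m})(1-q^{2s-m})$. Adding the error of the first step proves the lemma.
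\end{proof}

The space $V$ need not be hyperbolic, so we cover $V_0$ by local hyperbolic subspaces with a large common part.

\begin{lemma}\label{lem:cover}
There are a hyperbolic subspace $R$ with $m\ge\lfloor n/3\rfloor$ planes and hyperbolic subspaces $U_1,\ldots,U_9\subseteq R^\perp$ such that every $W_i=R\oplus U_i$ is local and $W_1+\cdots+W_9=V_0$.
\end{lemma}

\begin{proof}
In the symplectic case take $R=V$ and $U_i=\{0\}$.

In the other cases, consider a space with an orthogonal basis $u_1,u_2,u_3$ of non-isotropic vectors. If the form is Hermitian or $q$ is odd, this space is spanned by isotropic vectors, each of which lies in a hyperbolic plane \cite{Tay92}. So it is the sum of three hyperbolic planes. If the form is Euclidean and $q$ is even, scale the basis to be orthonormal. The isotropic vectors then form one hyperbolic plane, with basis $u_1+u_2$, $u_2+u_3$. In this case we list that plane three times.

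Divide the coordinates into triples, with at most two left over. Choose a hyperbolic plane in each triple, and let $R$ be the sum of these planes. Then $R^\perp$ has an orthogonal basis $u_1,u_2,\ldots$ of non-isotropic vectors with disjoint supports of size at most three. In each space $\Span\{u_j,u_{j+1},u_{j+2}\}$ take the three planes above. Group all these planes by $j\bmod3$ and by their place in the list. This gives nine spaces $U_i$, each a sum of planes with disjoint supports of size at most nine. Their sum is $R^\perp\cap V_0$.
\end{proof}

An \emph{ideal round} consists of independent sweeps of $W_1,\ldots,W_9$, followed by a second such pass.

\begin{proposition}\label{prop:round}
Let $1\le s\le n/20$ and $\mathbf v\in V^s$.

(i) The image of $\mathbf v$ under an ideal round is within distance $2^{-\Omega(n)}$ of the uniform distribution on the orbit of $\mathbf v$.

(ii) If the entries of $\mathbf v$ are linearly independent modulo $V_1$, this orbit has at least $q^{sn-s^2-s-2}$ elements.
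\end{proposition}

\begin{proof}
The group fixes $V_1$ pointwise. So the image of a tuple is determined by the image of a maximal subtuple that is independent modulo $V_1$, and we may assume that $\mathbf v$ itself is independent modulo $V_1$. Let $m$ be the number of planes of $R$, and note that $q^{3s-m}=2^{-\Omega(n)}$. Call a tuple \emph{regular} if the $X$-part of its projection on $R$ has rank $s$.

Suppose that the projection of a tuple on $W_i$ is linearly independent. Under the distribution $\nu_\Gamma$ for $W_i$, regularity fails with probability at most $q^{s-m}$. By Lemma \ref{lem:resample}, every element of $\mathcal H_s$ is the Gram matrix of the same number of regular tuples in $R^s$. Hence Lemma \ref{lem:sweep} shows that, up to an error $4q^{3s-m}$, a sweep of $W_i$ has the following effect:
\begin{quote}
$(*)$ Add a uniform element of $U_i^s$ to the $R^\perp$-component. Then choose the $R$-component uniformly among the regular tuples that restore the Gram matrix.
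\end{quote}

We claim that the first pass makes $\mathbf v$ regular, except with probability $O(q^{s-m})$. Let $v$ be a nontrivial combination of its entries. Since $v\notin V_1=V_0^\perp$, there is a first $i$ such that $v$ is not orthogonal to $W_i$. The earlier sweeps fix $v$. Apply $(*)$ with $s=1$ to sweep $i$ and to each later sweep. At the end of the pass, the $x$-part of the projection of $v$ on $R$ is nonzero, except with probability $O(q^{-m})$. A union bound over the combinations proves the claim.

During the second pass, $(*)$ applies nine times. As the $U_i$ span $R^\perp\cap V_0$, the outcome is within distance $\eta=O(q^{3s-m})$ of the uniform distribution on
\begin{align*}
\Lambda(\mathbf v)=\{\mathbf w\in\mathbf v+V_0^s:\ \mathbf w\text{ is regular and has the same Gram matrix as }\mathbf v\}.
\end{align*}
This set is the same for all tuples in one orbit. Any two of them therefore have output distributions within distance $2\eta$. The average of these distributions over the orbit is uniform, which proves (i).

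At least half of the $s\times m$ matrices have rank $s$, and $|\mathcal H_s|\le q^{s^2}$. Hence
\begin{align*}
|\Lambda(\mathbf v)|\ge q^{s(n-2m-1)}\cdot\tfrac12q^{sm}\cdot q^{sm-s^2}=\tfrac12q^{sn-s^2-s}.
\end{align*}
Since $\eta\le1/2$, at least half of $\Lambda(\mathbf v)$ lies in the orbit. This proves (ii).
\end{proof}

Let $\mu_0$ be obtained from the ideal round by replacing each of its $72$ uniform factors with the distribution of Proposition \ref{prop:unip}. It does not depend on $s$.

\begin{theorem}\label{thm:gap}
The distribution $\mu_0$ is supported on isometric circuits of size $O(n)$ and depth $O(\log n)$, and
\begin{align*}
\|P_s(\mu_0)-\Pi_s\|\le2^{-\Omega(n)}\qquad\text{for all }s\le n/20.
\end{align*}
\end{theorem}

\begin{proof}
Let $P$ be the average of $\rho_s$ over the ideal round. By Proposition \ref{prop:round}, the absolute row sums of $P-\Pi_s$ are $2^{-\Omega(n)}$. Its absolute column sums are at most $2$, because both matrices are doubly stochastic. Schur's test gives $\|P-\Pi_s\|\le2^{-\Omega(n)}$.

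The restriction of $\rho_s$ to an abelian group is a sum of complex characters. Replacing the uniform distribution on that group by one of bias $\beta$ therefore changes the average of $\rho_s$ by at most $\beta$ in norm. All the averages have norm at most one, so $\|P_s(\mu_0)-P\|\le72\cdot2^{-\Omega(n)}$.
\end{proof}

\section{Exact parametrization of the isometry groups}\label{sec:exact}

We remove the error by changing the probabilities of the circuits slightly. No new circuits are added, so the bounds on size and depth survive. Related passages from approximate to exact independence appear in Austrin and H{\aa}stad \cite{AH11} and in Alon and Lovett \cite{AL13}.

In the next two lemmas, $G$ is a compact group and $\E_G$ is its Haar average. We let $\rho$ be a continuous real orthogonal representation of dimension $N$ whose entry $\rho_{11}$ is identically $1$.

\begin{lemma}\label{lem:weight}
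Let $\nu$ be a finitely supported distribution on $G$ with
\begin{align*}
\|\E_\nu(\rho\otimes\rho)-\E_G(\rho\otimes\rho)\|\le\lambda<\frac1{2N^4}.
\end{align*}
There is a unique linear combination $h$ of the entries of $\rho$ such that $\E_\nu(h\rho)=\E_G\rho$. It satisfies $|h-1|\le2N^4\lambda$ everywhere. In particular, $h\nu$ is a probability distribution.
\end{lemma}

\begin{proof}
Let $\mathcal F$ and $\mathcal F_2$ be the subspaces of $L^2(G)$ spanned by the entries of $\rho$ and of $\rho\otimes\rho$. Their dimensions are at most $N^2$ and $N^4$, and both are invariant under right translation. If $\phi_1,\ldots,\phi_d$ is an orthonormal basis of such a space, then $\sum\phi_i^2$ is translation invariant and hence equal to $d$. So $\|f\|_\infty\le\sqrt d\,\|f\|_2$ on that space.

Every irreducible constituent of $\mathcal F_2$ occurs in $\rho\otimes\rho$. Thus, for $f\in\mathcal F_2$, the function $g\mapsto\E_{x\sim\nu}f(gx)-\E_Gf$ lies in $\mathcal F_2$ and has $L^2$ norm at most $\lambda\|f\|_2$. Evaluating at the identity gives $|\E_\nu f-\E_Gf|\le N^2\lambda\|f\|_2$. For $f,f'\in\mathcal F$ we have $ff'\in\mathcal F_2$ and $\|ff'\|_2\le N\|f\|_2\|f'\|_2$. Therefore
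\begin{align*}
|\E_\nu(ff')-\E_G(ff')|\le N^3\lambda\,\|f\|_2\|f'\|_2.
\end{align*}
Define an operator $B$ on $\mathcal F$ by $\E_G((Bf)f')=\E_\nu(ff')$. We have shown that $\|B-\Id\|\le N^3\lambda<1/2$. The required identity says that $Bh=1$. Its unique solution satisfies $\|h-1\|_2\le2N^3\lambda$, and hence $\|h-1\|_\infty\le2N^4\lambda<1$. The entry $\rho_{11}$ gives $\E_\nu h=1$.
\end{proof}

Our method for computing $h$ takes exponential time, but a sampler needs $h$ only with exponentially small probability. A similar device is used for Markov chains in \cite{GLMP24}.

\begin{lemma}\label{lem:sample}
Let $t\le n$ and $2^n\le N\le2^{O(tn)}$. Let $\nu_0$ be a finitely supported distribution on circuits for elements of $G$, which can be sampled in polynomial time. Put $P=\E_{\nu_0}(\rho\otimes\rho)$ and $\Pi=\E_G(\rho\otimes\rho)$, and assume that $\|P-\Pi\|\le2^{-\Omega(n)}$. Assume also that $P$, and the value of $\rho$ on each circuit, have entries in $\mathbb Q(\sqrt2)$ and can be computed exactly in time $N^{O(1)}$.

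Then there is a distribution $\mu$ on products of $O(t)$ circuits from the support of $\nu_0$ such that $\E_\mu\rho=\E_G\rho$. It can be sampled exactly in expected time polynomial in $n$.
\end{lemma}

\begin{proof}
Let $\nu$ be the distribution of a product of $r$ independent samples. Since $P\Pi=\Pi P=\Pi$, we have $\|P^r-\Pi\|=\|(P-\Pi)^r\|\le2^{-\Omega(rn)}$.

The matrix $\Pi$ is the orthogonal projector onto $\ker(P-\Id)$, and $\E_G\rho$ is a submatrix of it. The equation $\E_\nu(h\rho)=\E_G\rho$ is a linear system with $N^2$ unknowns, whose coefficients are entries of $P^r$. Hence, whenever Lemma \ref{lem:weight} applies, $h$ can be evaluated exactly on a sample in time $O((rN)^b)$. Here $b$ is a constant that does not depend on $r$.

Put $\theta=N^{-b}$. Choose $r=O(t)$ so large that Lemma \ref{lem:weight} applies and gives $|h-1|\le\theta$, and let $\mu=h\nu$. To sample $\mu$, draw $g$ from $\nu$ and a uniform number $\tau\in[0,1+\theta]$, generating its digits as they are needed. Accept $g$ if $\tau\le h(g)$, and otherwise start again. A trial succeeds with probability $1/(1+\theta)$. If $\tau\le1-\theta$, we accept without computing $h$. The expected time spent on $h$ in a trial is therefore $O(\theta(rN)^b)=O(r^b)$.
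\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\G_n$ be the isometry group of the Euclidean, Hermitian or symplectic form on $\F_q^n$, and let $1\le t\le n/40$. There is a $t$-uniform distribution on $\G_n$ supported on isometric circuits of size $O(tn)$ and depth $O(t\log n)$. It can be sampled exactly in expected time polynomial in $n$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:sample} with $\rho=\rho_t$, $N=q^{tn}$ and $\nu_0=\mu_0$. The zero tuple supplies the entry $\rho_{11}$. Since $\rho_t\otimes\rho_t=\rho_{2t}$, Theorem \ref{thm:gap} gives the norm estimate. By Proposition \ref{prop:unip}, $P_{2t}(\mu_0)$ is a product of $O(n)$ matrices, each an explicit rational average of $O(n)$ permutation matrices. So it can be computed in time $N^{O(1)}$.
\end{proof}

\begin{remark}
For fixed $t$, both bounds are optimal up to constant factors. By Proposition \ref{prop:round}(ii), the orbit of $\mathbf e_1$ has at least $q^{n-4}$ elements and so contains a vector of weight $\Omega(n)$. Reaching that vector needs size $\Omega(n)$ and depth $\Omega(\log n)$. For general $t$, some orbit on $V^t$ has $q^{\Omega(tn)}$ elements, whereas there are only $n^{O(g)}$ circuits of size at most $g$. Thus the size in Theorem \ref{thm:main} is always within a factor $O(\log n)$ of the optimum.
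\end{remark}

\section{LCD codes and self-dual codes of linear complexity}\label{sec:codes}

We return to the codes $\C=\C_0Q$. Since $\C^\perp=\C_0^\perp Q$, the code $\C$ is LCD or self-dual whenever $\C_0$ is.

\begin{lemma}\label{lem:contain}
Let $\C_0\subseteq V$ have dimension $k$, and let $Q$ be $t$-uniform with $t\le n/40$. If $s\le t$ and $v_1,\ldots,v_s$ are linearly independent modulo $V_1$, then
\begin{align*}
\Pr[v_1,\ldots,v_s\in\C_0Q]\le q^{-s(n-k)+s^2+s+2}.
\end{align*}
\end{lemma}

\begin{proof}
Each of the $q^{sk}$ tuples in $\C_0^s$ is sent to $\mathbf v=(v_1,\ldots,v_s)$ with probability either $0$ or the reciprocal of the size of the orbit of $\mathbf v$. Now use Proposition \ref{prop:round}(ii).
\end{proof}

Write $\mathrm{Vol}(d)=\sum_{i<d}\binom ni(q-1)^i$. The condition $\mathrm{Vol}(d)\le q^{n-k-6}$ below is the GV condition, up to an additive constant in the dimension.

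\begin{theorem}\label{thm:lcd}
Let the form be Euclidean or Hermitian, let $0<k<n$, and suppose that
\begin{align*}
\mathrm{Vol}(d)\le q^{n-k-6},\qquad\mathrm{Vol}(d')\le q^{k-6}.
\end{align*}
In expected polynomial time one can sample an $[n,k]$ LCD code $\C$, with generator matrices for $\C$ and $\C^\perp$, such that:

(i) the masking map (\ref{eq:mask}) and its inverse have linear circuits of size $O(n)$ and depth $O(\log n)$;

(ii) with probability at least $1/2$, the minimum distances of $\C$ and $\C^\perp$ are at least $d$ and $d'$.

\noindent Under the hypotheses of Proposition \ref{prop:orbits}, $\C$ can be taken in any prescribed orbit of LCD codes.
\end{theorem}

\begin{proof}
Let $Q$ come from Theorem \ref{thm:main} with $t=1$, and put $\C=\C_0Q$ with $\C_0=\Span\{\mathbf e_1,\ldots,\mathbf e_k\}$. Take the first $k$ rows of $Q$ for $G$ and the others for $H$. The masking map is then $Q$ itself, which gives (i).

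For the other codes $\C_0$ of Proposition \ref{prop:orbits}, it suffices to check (i) for $\C_0$. In case (ii) of that proposition only two coordinates are mixed. In case (iii), for a repetition code of odd length $\ell$, use the map
\begin{align*}
v_i=x+y_i\quad(i<\ell),\qquad v_\ell=x+\sum_{i<\ell}y_i.
\end{align*}
Its inverse is $x=\sum_{i\le\ell}v_i$, $y_i=v_i+x$. Binary trees compute both maps within the stated bounds.

The nonzero vectors of $V_1$ have weight $n$. By Lemma \ref{lem:contain} with $s=1$, the code $\C$ has a nonzero word of weight less than $d$ with probability at most $\mathrm{Vol}(d)q^{k-n+4}\le1/4$. The same bound holds for $\C^\perp$ and $d'$.
\end{proof}

In particular, the two encoders, the two syndrome maps and the orthogonal projection onto $\C$ all have linear size.

\begin{corollary}\label{cor:selfdual}
Suppose that Euclidean, respectively Hermitian, self-dual codes of length $n$ exist over $\F_q$, and that $\mathrm{Vol}(d)\le q^{n/2-6}$. Then there is such a code with minimum distance at least $d$ and an encoder of size $O(n)$ and depth $O(\log n)$.
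\end{corollary}

\begin{proof}
The length is even, and it is divisible by four in the Euclidean case with $q\equiv3\pmod4$. So we can take for $\C_0$ a direct sum of self-dual codes of length two or four, and argue as above.
\end{proof}

Larger values of $t$ give finer properties. As an example, the argument of Zyablov and Pinsker \cite{ZP81} yields list decoding up to capacity. Let $H_q$ be the $q$-ary entropy function.

\begin{corollary}
Fix $0<p<1-1/q$ and $\eta>0$, and put $t=\lceil2/\eta\rceil$. In Theorem \ref{thm:lcd} and Corollary \ref{cor:selfdual}, use a $t$-uniform $Q$ from Theorem \ref{thm:main}, so that the circuits have size $O(tn)$. If the rate of $\C$ is at most $1-H_q(p)-\eta$, then, with probability $1-O_\eta(q^{-n})$, every Hamming ball of radius $pn$ contains at most $q^t$ codewords.
\end{corollary}

\begin{proof}
Among more than $q^t$ vectors there are $t$ that are independent modulo $V_1$. There are $q^n$ balls, each of size at most $q^{H_q(p)n}$. By Lemma \ref{lem:contain}, the failure probability is at most $q^{n-t\eta n+t^2+t+2}$.
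\end{proof}

\begin{remark}
Take the symplectic form on $\F_2^{2n}$. Every gate lifts to a Clifford gate on at most two qubits. Let $\C_0$ be the normalizer space, of dimension $n+k$, of the trivial $[[n,k]]$ stabilizer code. If $\sum_{i<d}3^i\binom ni\le2^{n-k-5}$, Lemma \ref{lem:contain} gives a pure stabilizer code of distance at least $d$. Its encoder has $O(n)$ Clifford gates and depth $O(\log n)$, and acts only on the $n$ code qubits.
\end{remark}

\section{The symplectic case and exact unitary designs}\label{sec:designs}

In this section $n$ counts qubits, $V=\F_2^{2n}$, and all constants are absolute. As in \cite{CLLW16}, an \emph{exact unitary $t$-design} is a finitely supported probability distribution on $U(2^n)$ for which the average of conjugation by $U^{\otimes t}$ equals the Haar average. Let $T=\mathrm{diag}[1,e^{i\pi/4}]$. Clifford gates and $T$ gates generate a dense subgroup of $U(2^n)$, up to phases.

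We need the following theorem of Gross, Nezami and Walter \cite{GNW21}. Let $\Sigma_s$ be the set of $s$-dimensional subspaces $\Lambda\subseteq\F_2^s\times\F_2^s$ that contain the all-one vector and satisfy $\wt(x)\equiv\wt(y)\pmod4$ for all $(x,y)\in\Lambda$. Put
\begin{align*}
r_\Lambda=2^{-s/2}\sum_{(x,y)\in\Lambda}|x\rangle\langle y|.
\end{align*}

\begin{proposition}\label{prop:gnw}
For $n\ge s-1$, the operators $r_\Lambda^{\otimes n}$ with $\Lambda\in\Sigma_s$ form a basis of the space of operators that commute with $U^{\otimes s}$ for all Clifford unitaries $U$ on $n$ qubits.
\end{proposition}

The use of this basis to analyse non-Clifford gates, and the constant $7/8$ below, come from Haferkamp et al.\ \cite{HMH23}.

\begin{theorem}\label{thm:design}
There is a constant $C$ such that, whenever $n\ge Ct^2$, there is an exact unitary $t$-design on $n$ qubits supported on circuits with $O(tn)$ Clifford and $T$ gates, depth $O(t\log n)$ and no ancillas. It can be sampled exactly in expected polynomial time. For $t\le3$, Clifford gates suffice.
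\end{theorem}

\begin{proof}
Put $s=2t$. Define $\nu_0$ by three independent stages: a uniform Pauli operator, the Clifford lift of a circuit drawn from $\mu_0$, and an independent uniform element of $\{T^0,\ldots,T^7\}$ on each qubit. We study the average of conjugation by $U^{\otimes s}$, acting on operators with the Hilbert--Schmidt norm. Let $\Pi_{\mathrm{Cl}}$ and $\Pi_{\mathrm H}$ be the Clifford and Haar averages.

The first stage projects onto the span of the Pauli tensors $P_1\otimes\cdots\otimes P_s$ whose labels $v_1,\ldots,v_s\in V$ have sum zero. Fix the phase of each such tensor by the condition $P_1\cdots P_s=\Id$. Conjugation preserves this condition. So a Clifford unitary permutes these orthogonal tensors exactly as its symplectic matrix permutes their labels. By Theorem \ref{thm:gap}, the average of the first two stages is within $2^{-\Omega(n)}$ of $\Pi_{\mathrm{Cl}}$.

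The third stage averages to $\Theta^{\otimes n}$, where $\Theta$ deletes the terms $|x\rangle\langle y|$ with $\wt(x)\not\equiv\wt(y)\pmod8$. We claim that, for each $\Lambda\in\Sigma_s$,
\begin{align}\label{eq:78}
\Theta r_\Lambda=r_\Lambda\qquad\text{or}\qquad\|\Theta r_\Lambda\|^2\le7/8.
\end{align}
Parametrize $\Lambda$ linearly by $u\in\{0,1\}^s$. As an integer, the parity of the bits $u_j$ with $j\in J$ equals
\begin{align*}
\sum_{\emptyset\ne K\subseteq J}(-2)^{|K|-1}\prod_{j\in K}u_j.
\end{align*}
Thus $\wt(x)-\wt(y)$ is an integer multilinear polynomial in $u$, whose coefficients of degree greater than three are divisible by $8$. All its values are divisible by $4$, and hence so are all its coefficients. It follows that $(\wt(x)-\wt(y))/4\bmod2$ has degree at most three. If this polynomial is nonzero, it equals $1$ on at least one eighth of $\Lambda$. This proves (\ref{eq:78}).

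In the first case of (\ref{eq:78}), $r_\Lambda^{\otimes n}$ is invariant under all Clifford and $T$ gates. By density it lies in the image of $\Pi_{\mathrm H}$.

Let $M=|\Sigma_s|\le2^{2s^2}$. The $r_\Lambda$ are unit vectors, and distinct ones have inner product $2^{-s}|\Lambda\cap\Lambda'|\le1/2$. For large $C$, the Gram matrix of the $r_\Lambda^{\otimes n}$ is therefore within $M2^{-n}\le1/2$ of the identity. Let $\xi$ be a unit vector in the image of $\Pi_{\mathrm{Cl}}-\Pi_{\mathrm H}$. By Proposition \ref{prop:gnw} we can write $\xi=\sum c_\Lambda r_\Lambda^{\otimes n}$, and then $|c_\Lambda|\le2$. In the first case of (\ref{eq:78}), $\xi$ is orthogonal to $r_\Lambda^{\otimes n}$, which forces $|c_\Lambda|\le2M2^{-n}$. Consequently
\begin{align*}
\|\Theta^{\otimes n}\xi\|\le2M^22^{-n}+2M(7/8)^{n/2}=2^{-\Omega(n)}.
\end{align*}
Since $\Theta^{\otimes n}\Pi_{\mathrm H}=\Pi_{\mathrm H}$, the average over $\nu_0$ is within $2^{-\Omega(n)}$ of $\Pi_{\mathrm H}$.

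Now let $\rho$ be conjugation by $U^{\otimes t}$ on Hermitian operators, written in the Pauli basis with the identity first. It is real orthogonal of dimension $N=4^{tn}$, and $\rho\otimes\rho$ is the real form of the representation just studied. On our gates its entries lie in $\mathbb Q(\sqrt2)$. The average over $\nu_0$ can be computed in time $N^{O(1)}$, using $P_s(\mu_0)$ and the descriptions of the three stages above. Lemma \ref{lem:sample} gives the design and the sampler.

For $t\le3$, use a uniform Pauli operator followed by the lift of a $3$-uniform circuit from Theorem \ref{thm:main}. By the second paragraph of this proof, applied with $s=3$, its third moment is that of the Clifford group. That group is a $3$-design \cite{Web16,Zhu17}.
\end{proof}

\section{Concluding remarks}

For the action on boundedly many vectors, the orthogonal, unitary and symplectic groups can be replaced without error by circuits of linear size and logarithmic depth. Each orbit of LCD codes found in \cite{CMTQ19} therefore contains codes on the GV bound whose masking map has optimal complexity. The same construction yields exact unitary designs of every fixed order with optimal size and depth.

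The results have limits. The codes are randomized, we give no efficient error-correcting algorithm for them, and we have not optimized the constants. The distance protects the masked word; we make no claim about probes on the internal wires of the masking circuit. Our designs have nonuniform weights, and their gates may join any two qubits. It would be interesting to obtain uniform weights, and to extend Theorem \ref{thm:design} beyond $t=O(\sqrt n)$.

\end{document}
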